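\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem*{Definitionx}{Definition}
\newtheorem*{Questionx}{Question}
\newtheorem{Example}[Definition]{Example}
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem*{Theoremx}{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

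\begin{document}

\title[Vector fields on hyperk\"ahler varieties]{Vector fields on hyperk\"ahler varieties\\ and $1$-forms on surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rudakov and Shafarevich proved that a K3 surface in characteristic $p>0$ has no non-zero global vector fields. We extend their theorem to hyperk\"ahler varieties of any dimension $2n$ with $p\nmid 2n$, without assuming that they lift to characteristic $0$ or modulo $p^2$. The proof rests on an identity satisfied by the obstruction to lifting modulo $p^2$. On a surface, the identity says that a natural pairing on global $1$-forms is alternating, and we prove this in every characteristic, including $2$. It follows that all global $1$-forms on a surface with $p_g\leq 1$ are closed. In particular, we obtain a short proof of the theorem of Rudakov and Shafarevich that uses neither unirationality, nor elliptic fibrations, nor lattice theory.
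\end{abstract}

\maketitle

{\bf Contents}
\begin{itemize}
\item[\S \ref{introduction}] Introduction \hfill \pageref{introduction}
\item[\S \ref{generalities}] Generalities \hfill \pageref{generalities}
\item[\S \ref{even}] Forms on varieties of even dimension \hfill \pageref{even}
\item[\S \ref{two}] Forms on surfaces in characteristic $2$ \hfill \pageref{two}
\item[\S \ref{examples}] Examples \hfill \pageref{examples}
\item[\S \ref{proofs}] Proofs of the main theorems \hfill \pageref{proofs}
\item[\S \ref{appendix}] Appendix: Some local identities \hfill \pageref{appendix}
\end{itemize}

\section{Introduction}\label{introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$ of characteristic $p>0$. The space $H^0(X,T_X)$ of global vector fields is the Lie algebra of the automorphism scheme $\Aut_X$. If it vanishes, then $\Aut_X$ is \'etale, $X$ has a universal formal deformation, and moduli stacks are Deligne--Mumford at $X$. The best known vanishing result of this kind is the theorem of Rudakov and Shafarevich \cite{RS} for K3 surfaces. It is the starting point of their deformation theory, and in particular of Deligne's lifting theorem \cite{Deligne}. Over $\mathbb{C}$, the same vanishing holds by Hodge symmetry for the analogues of K3 surfaces in all dimensions. In positive characteristic, we define these analogues as follows.

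\begin{Definitionx}
A smooth projective variety $X$ of dimension $2n>0$ is \emph{hyperk\"ahler} if
\begin{enumerate}
\item[(H1)] $H^0(X,\Omega^2_X)$ is spanned by a nowhere degenerate form $\sigma$,
\item[(H2)] $H^2(X,\OO_X)$ is spanned by a class $\theta$ with $\theta^n\neq 0$, and
\item[(H3)] $H^1(X,\OO_X)=0$ and $\Pic(X)$ is torsion-free.
\end{enumerate}
\end{Definitionx}

Over $\mathbb{C}$, this is the usual notion (see \cite{Schwald}), and $\theta$ is the conjugate of $\sigma$. For $n\leq 2$, Serre duality shows that (H2) just says $h^2(X,\OO_X)=1$. Condition (H3) says that the group scheme $\Pic^\tau_X$ is trivial.

\begin{Questionx}[{\bf A}]
Can a hyperk\"ahler variety in characteristic $p$ carry a non-zero global vector field?
\end{Questionx}

The form $\sigma$ identifies vector fields with $1$-forms. If all global $1$-forms are closed, then they are governed by the Picard scheme, and (H3) forces them to vanish. However, Mumford \cite{Mumford} showed that global $1$-forms need not be closed in characteristic $p$, even on surfaces. So the real difficulty lies in the next question.

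\begin{Questionx}[{\bf B}]
Which conditions on the coherent cohomology of $X$ force all global $1$-forms to be closed?
\end{Questionx}

For K3 surfaces, Rudakov and Shafarevich first show that a vector field makes the surface unirational, and then study vector fields on elliptic surfaces. Martin \cite{Martin} corrected and completed the second step as part of his work on automorphism schemes of elliptic surfaces. Nygaard \cite{Nygaard} and Lang and Nygaard \cite{LN} gave proofs based on $p$-adic cohomology. All of these arguments use properties that are special to K3 surfaces. Question (B) has also been answered for some other classes of surfaces, by Nygaard \cite{Nygaard2} under hypotheses on Witt vector cohomology and by Liedtke \cite{Liedtke} for numerical Godeaux surfaces.

In higher dimensions, Question (A) has a negative answer if $X$ lifts to $W_2(k)$, by Deligne and Illusie \cite{DI}. For K3 surfaces, however, liftability is deduced from the absence of vector fields. The recent theory of irreducible symplectic varieties in positive characteristic, due to Yang \cite{Yang} and Fu, Huang, and Li \cite{FHL}, starts from a lifting to characteristic $0$ with the same Hodge numbers, so that $H^0(X,T_X)=0$ is part of the hypothesis.

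In this article, we address both questions without any assumption on liftability or on the height. The proofs of the following results are given in Section \ref{proofs}.

\begin{Theoremx}[{\bf A}]
Let $X$ be a hyperk\"ahler variety of dimension $2n$ over $k$. Assume that
\begin{enumerate}[(a)]
\item $p\nmid 2n$, or
\item $n=1$, or
\item some intersection number $(L_1\cdots L_{2n})$ of line bundles on $X$ is prime to $p$.
\end{enumerate}
Then, $H^0(X,T_X)=H^0(X,\Omega^1_X)=0$.
\end{Theoremx}

In particular, there are no vector fields on hyperk\"ahler fourfolds in odd characteristic. If (H3) is dropped, we show that $H^0(X,T_X)=0$ if and only if $X$ has no non-trivial $\alpha_p$- or $\mu_p$-torsors (see Theorem \ref{refined}).

\begin{Corollary}\label{modulicorollary}
Let $X$ be as in Theorem (A). Then, $\Aut_X$ is \'etale, the deformation functor $\Def_X$ is prorepresentable, and $H^2_{\cris}(X/W(k))$ is torsion-free.
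\end{Corollary}

Thus, moduli stacks of polarized hyperk\"ahler varieties of dimension $2n$ have unramified stabilizers over $\mathbb{Z}[\frac{1}{2n}]$. For surfaces, we need no symplectic form and no restriction on $p$.

\begin{Theoremx}[{\bf B}]
Let $X$ be a smooth projective surface over $k$ and let $p_g=h^0(X,\Omega^2_X)$. Then, the following hold:
\begin{enumerate}[(i)]
\item If $p_g$ is odd, then $d:H^0(X,\Omega^1_X)\to H^0(X,\Omega^2_X)$ is not surjective.
\item If $p_g\leq 1$, then all global $1$-forms on $X$ are closed.
\item If $p_g=1$, $H^1(X,\OO_X)=0$, and $\Pic(X)[p]=0$, then $H^0(X,T_X)=H^0(X,\Omega^1_X)=0$. Moreover, the Hodge--de Rham spectral sequence of $X$ degenerates at $E_1$ and the crystalline cohomology of $X$ is torsion-free.
\end{enumerate}
\end{Theoremx}

Part (iii) contains the theorem of Rudakov and Shafarevich, and shows that it does not depend on the triviality of the canonical sheaf. Parts (ii) and (iii) fail for $p_g=2$, as shown by some of the elliptic surfaces in \cite{Martin} (see Example \ref{genustwo}).

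Both theorems come from an identity that holds on all varieties of even dimension. Let $\ob(X)\in H^2(X,T_X)$ be the obstruction to lifting $X$ to $W_2(k)$. Contraction with this class is a linear map
$$
u:H^0(X,\Omega^1_X)\to H^2(X,\OO_X).
$$
We write $\sigma^{[n]}$ for the $n$-th divided power of a $2$-form $\sigma$.

\begin{Theoremx}[{\bf C}]
Let $X$ be a smooth projective variety of dimension $2n$ over $k$. Assume that $p\nmid 2n$ or $n=1$. Then, every global $1$-form $\lambda$ satisfies
$$
(d\lambda)^{[n]}\cdot u(\lambda)^n=0\quad\text{in } H^{2n}(X,\Omega^{2n}_X).
$$
In particular, on every surface, the pairing $(\lambda,\lambda')\mapsto \Tr(d\lambda\cdot u(\lambda'))$ is alternating.
\end{Theoremx}

On a compact complex surface, holomorphic $1$-forms are closed because $\int d\lambda\wedge\overline{d\lambda}=0$. Theorem (C) is a substitute for this formula, with $u(\lambda)$ in the place of $\overline{d\lambda}$. Finally, as for K3 surfaces, the absence of vector fields leads to a lifting result.

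\begin{Theoremx}[{\bf D}]
Let $X$ be as in Theorem (A). Assume that, for some ample line bundle $L$, the pairing $(a,b)\mapsto \Tr(a\,b\,c_1(L)^{2n-2})$ on $H^2_{\dR}(X)$ is non-degenerate. Then, $X$ lifts to $W_2(k)$. If, additionally, $p>2n$, then the Hodge--de Rham spectral sequence of $X$ degenerates at $E_1$ and Kodaira vanishing holds on $X$.
\end{Theoremx}

\begin{Remark}
We do not know the answer to Question (A) if $n\geq 2$, $p\mid 2n$, and all intersection numbers of line bundles are divisible by $p$. Nor do we know whether (H2) can be dropped from Theorem (A). This condition is not part of the definition used by Fu and Li \cite{FL}, who also replace (H3) by the triviality of the \'etale fundamental group; see Example \ref{enriques}.
\end{Remark}

\begin{Remark}
The passage from closedness of all $1$-forms to their vanishing is classical, and it is also the last step in \cite{LN}. That the pairing in Theorem (C) should be alternating was suggested by the duality theory of Brauer groups of surfaces, in particular by \cite{CF}, and by Datta's work \cite{Datta} on skew-symmetric biextensions. The computation in characteristic $2$ is modelled on Wu's formula. We do not use the results of \cite{CF} or \cite{Datta}.
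\end{Remark}

The article is organized as follows. In Section \ref{generalities}, we collect standard facts on Hodge cohomology and on the class $\ob(X)$. In Section \ref{even}, we prove the identity of Theorem (C) up to a factor of $2n$, and in Section \ref{two} we remove this factor for surfaces by working modulo $8$. Section \ref{examples} discusses the hypotheses by means of examples, and Section \ref{proofs} deduces the main theorems. Two computations in local coordinates are postponed to the Appendix.

\section{Generalities}\label{generalities}

From now on, all varieties are smooth, projective, and connected over $k$. We write $W_m=W_m(k)$, and we denote by $\iota_v$ and $L_v=d\iota_v+\iota_v d$ the contraction with and the Lie derivative along a vector field $v$.

\subsection{Hodge cohomology}\label{hodge}
Let $X$ be a variety of dimension $N$. The Hodge cohomology $\bigoplus H^j(X,\Omega^i_X)$ is a graded commutative algebra on which $d$ acts as a derivation. Let $\Tr:H^N(X,\Omega^N_X)\to k$ be the trace isomorphism. The Cartier operator $C$ on $\Omega^N_X$ is the trace map of Frobenius, so that
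\begin{equation}\label{cartiertrace}
\Tr(\beta)=\Tr(C\beta)^p\quad\text{for all }\beta\in H^N(X,\Omega^N_X).
\end{equation}
Since $C$ kills exact forms, this implies Stokes' formula:
\begin{equation}\label{stokes}
d:H^N(X,\Omega^{N-1}_X)\to H^N(X,\Omega^N_X)\ \text{ is zero}.
\end{equation}

A line bundle $L$ has a class $c_1(L)\in H^1(X,\Omega^1_X)$, and $\Tr(c_1(L_1)\cdots c_1(L_N))$ is the intersection number $(L_1\cdots L_N)$ modulo $p$, up to sign. If $L_3,\dots,L_N$ are very ample and the surface $S$ is cut out by general members of their linear systems, then the projection formula gives
\begin{equation}\label{projection}
\Tr_X\big(\beta\cdot c_1(L_3)\cdots c_1(L_N)\big)=\pm\Tr_S(\beta|_S)
\end{equation}
for $\beta\in H^2(X,\Omega^2_X)$. The same formula holds in de Rham cohomology.

A $2$-form $\sigma$ has divided powers $\sigma^{[m]}\in\Omega^{2m}_X$. Locally, they are obtained by lifting $\sigma$ to a form $\tilde\sigma$ over $W(k)$ and reducing $\tilde\sigma^m/m!$, whose coefficients are integral polynomials in those of $\tilde\sigma$. Hence,
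\begin{equation}\label{divided}
\sigma\wedge\sigma^{[m-1]}=m\sigma^{[m]},\qquad \iota_v\sigma^{[m]}=\iota_v\sigma\wedge\sigma^{[m-1]},\qquad d\sigma^{[m]}=d\sigma\wedge\sigma^{[m-1]}.
\end{equation}
If $N=2n$, then $\sigma^{[n]}$ is the Pfaffian of $\sigma$. It trivializes $\Omega^{2n}_X$ if and only if $\sigma$ is nowhere degenerate.

\subsection{Closed forms and torsors}
By \cite[Proposition III.4.14]{Milne}, the flat cohomology groups $H^1(X,\alpha_p)$ and $H^1(X,\mu_p)$ are the groups of closed global $1$-forms $\lambda$ with $C\lambda=0$ and $C\lambda=\lambda$, respectively. On the other hand, $H^1(X,\alpha_p)$ is the kernel of Frobenius on $H^1(X,\OO_X)$, and $H^1(X,\mu_p)=\Pic(X)[p]$.

\begin{Lemma}\label{torsors}
Assume that all global $1$-forms on $X$ are closed. Then, $H^0(X,\Omega^1_X)=0$ if and only if $X$ has no non-trivial $\alpha_p$- or $\mu_p$-torsors. This holds in particular if $H^1(X,\OO_X)=0$ and $\Pic(X)[p]=0$.
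\end{Lemma}

\begin{proof}
A non-trivial torsor gives a non-zero $1$-form. Conversely, assume that there are no such torsors. Since all global $1$-forms are closed, $C$ is a $p^{-1}$-linear endomorphism of the finite-dimensional space $H^0(X,\Omega^1_X)$. It is injective because $H^1(X,\alpha_p)=0$, hence bijective. As $k$ is algebraically closed, the space is then spanned by the fixed vectors of $C$, and these vanish because $H^1(X,\mu_p)=0$.
\end{proof}

\subsection{The obstruction to lifting}\label{obstruction}
Let $m\geq 2$ and let $\{U_i\}$ be a finite ordered affine open cover of $X$. Choose smooth liftings $\widetilde U_i$ of the $U_i$ to $W_m$ and, for $i<j$, isomorphisms of sheaves of $W_m$-algebras
$$
g_{ij}:\OO_{\widetilde U_j}|_{U_{ij}}\to\OO_{\widetilde U_i}|_{U_{ij}}
$$
that lift the identity. We use the same letters for the induced maps on differential forms. For $i<j<l$, we have
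$$
g_{ij}\,g_{jl}\,g_{il}^{-1}\equiv 1+p\,\xi_{ijl}\pmod{p^2}
$$
for a vector field $\xi_{ijl}$ on $U_{ijl}$. The \v Cech cocycle $\xi=(\xi_{ijl})$ represents $\ob(X)$. For a global $r$-form $\alpha$, we write $\iota_{\ob}\alpha\in H^2(X,\Omega^{r-1}_X)$ for the class of $(\iota_{\xi_{ijl}}\alpha)$. Thus, $u(\lambda)=\iota_{\ob}\lambda$.

Let $X'$ be the Frobenius twist of $X$ and consider the conjugate spectral sequence
$$
E_2^{ij}=H^i(X',\Omega^j_{X'})\Rightarrow H^{i+j}_{\dR}(X).
$$
The following result is due to Deligne and Illusie \cite[Th\'eor\`eme 3.5]{DI} for $j=1$, and to Achinger and Suh \cite[Theorem 1.3]{AS} in general. The case $j=2$ is needed only for Theorem (D).

\begin{Theorem}\label{differential}
Up to a sign that does not depend on $X$, the differential $d_2:H^0(X',\Omega^j_{X'})\to H^2(X',\Omega^{j-1}_{X'})$ is contraction with $\ob(X')$.
\end{Theorem}

Since $X'$ is the base change of $X$ along an automorphism of $k$ that lifts to $W_2$, we will not distinguish between $X$ and $X'$ when we compare ranks or check that a class vanishes.

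\begin{Corollary}\label{ranks}
The following hold:
\begin{enumerate}[(i)]
\item The maps $d$ and $u$ on $H^0(X,\Omega^1_X)$ satisfy $\rk(d)\leq\rk(u)$.
\item If $f:S\to X$ is a morphism of varieties, then $f^*u(\lambda)=u(f^*\lambda)$.
\end{enumerate}
\end{Corollary}

\begin{proof}
By Theorem \ref{differential}, the exact sequence of terms of low degree gives
$$
\dim H^1_{\dR}(X)=h^1(X,\OO_X)+\dim\ker(u).
$$
The Hodge--de Rham spectral sequence gives
$$
\dim H^1_{\dR}(X)\leq h^1(X,\OO_X)+\dim\ker(d).
$$
This proves Claim (i). Claim (ii) follows from the functoriality of the conjugate spectral sequence.
\end{proof}

\section{Forms on varieties of even dimension}\label{even}

The class $\ob(X)$ is not an arbitrary element of $H^2(X,T_X)$. Since every form on $X$ can be lifted locally, its Lie derivative along $\ob(X)$ vanishes.

\begin{Lemma}\label{lie}
Let $\alpha$ be a global $r$-form on a variety $X$. Then,
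$$
d(\iota_{\ob}\alpha)+\iota_{\ob}(d\alpha)=0\quad\text{in }H^2(X,\Omega^r_X).
$$
\end{Lemma}

\begin{proof}
We use the notation of Section \ref{obstruction} with $m=2$. Choose liftings $\alpha_i$ of $\alpha$ to $\widetilde U_i$ and write $g_{ij}\alpha_j=\alpha_i+p\mu_{ij}$ with $\mu_{ij}\in\Omega^r_X(U_{ij})$. Then,
$$
g_{ij}\,g_{jl}\,g_{il}^{-1}\alpha_i=g_{ij}\,g_{jl}(\alpha_l-p\mu_{il})=\alpha_i+p(\mu_{ij}+\mu_{jl}-\mu_{il}).
$$
The left hand side equals $\alpha_i+pL_{\xi_{ijl}}\alpha$. Hence, the cocycle $(L_{\xi_{ijl}}\alpha)$ is the coboundary of $(\mu_{ij})$, and the claim follows from $L_\xi=d\iota_\xi+\iota_\xi d$.
\end{proof}

\begin{Proposition}\label{mainidentity}
Let $X$ be a variety of dimension $2n$ and let $\lambda\in H^0(X,\Omega^1_X)$. Then,
$$
2n\cdot(d\lambda)^{[n]}\cdot u(\lambda)^n=0\quad\text{in }H^{2n}(X,\Omega^{2n}_X).
$$
\end{Proposition}

\begin{proof}
Set $\sigma=d\lambda$, $u=u(\lambda)$, and $\psi=\lambda\wedge\sigma^{[n-1]}$. By \eqref{divided}, we have $d\psi=n\sigma^{[n]}$. All classes below have even \v Cech degree, so the only signs are those of the exterior algebra.

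The form $\lambda\wedge\sigma^{[n]}$ has degree $2n+1$ and therefore vanishes. Contracting it with the vector fields $\xi_{ijl}$ gives
$$
u\,\sigma^{[n]}=\lambda\wedge\iota_{\ob}\sigma\wedge\sigma^{[n-1]}\quad\text{in }H^2(X,\Omega^{2n}_X).
$$
By Lemma \ref{lie}, we have $\iota_{\ob}\sigma=-du$. Hence,
$$
u\,\sigma^{[n]}=-\lambda\wedge du\wedge\sigma^{[n-1]}=du\wedge\psi.
$$
Now, apply \eqref{stokes} to the class $u^n\psi\in H^{2n}(X,\Omega^{2n-1}_X)$. We obtain
\[
0=d(u^n\psi)=n\,u^{n-1}du\wedge\psi+n\,u^n\sigma^{[n]}=2n\,u^n\sigma^{[n]}.\qedhere
\]
\end{proof}

If $p\mid 2n$, Proposition \ref{mainidentity} gives no information, and we will restrict to a surface instead. The next lemma provides a suitable one.

\begin{Lemma}\label{findsurface}
Let $X$ be a variety of dimension $2n$ with a nowhere degenerate $2$-form $\sigma$. Assume that some intersection number $(L_1\cdots L_{2n})$ is prime to $p$. Then, there are a class $\theta\in H^2(X,\OO_X)$ and a smooth surface $S\subseteq X$ with $(\sigma\cdot\theta)|_S\neq 0$.
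\end{Lemma}

\begin{proof}
Set $c_i=c_1(L_i)\in H^1(X,\Omega^1_X)$, so that $c_1\cdots c_{2n}\neq0$. Tensoring $L_i$ with the $p$-th power of a sufficiently ample line bundle does not change $c_i$, so we may assume that all $L_i$ are very ample.

For a local $1$-form $v$, let $v^\sharp$ be the vector field with $\iota_{v^\sharp}\sigma=v$. Contracting the equation $\sigma\wedge v_2\wedge\dots\wedge v_{2n}=0$ with $v_1^\sharp$, we get
$$
v_1\wedge\dots\wedge v_{2n}=-\sum_{j=2}^{2n}(-1)^j\,v_j(v_1^\sharp)\;\sigma\wedge v_2\wedge\dots\wedge\widehat{v_j}\wedge\dots\wedge v_{2n}.
$$
This is an identity of $\OO_X$-linear maps $(\Omega^1_X)^{\otimes 2n}\to\Omega^{2n}_X$. Applying it to the cup product $c_1\otimes\dots\otimes c_{2n}$ yields
$$
c_1\cdots c_{2n}=\sum_{j=2}^{2n}\pm\,\sigma\cdot\theta_j\cdot\prod_{i\neq 1,j}c_i,
$$
where $\theta_j\in H^2(X,\OO_X)$ is the image of $c_1\otimes c_j$ under $v\otimes w\mapsto w(v^\sharp)$. Choose $j$ such that the corresponding summand is non-zero. By \eqref{projection}, we can take $\theta=\theta_j$ and let $S$ be the intersection of general members of the $|L_i|$ with $i\neq 1,j$.
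\end{proof}

\section{Forms on surfaces in characteristic \texorpdfstring{$2$}{2}}\label{two}

In this section, $p=2$ and $X$ is a surface. We prove the following.

\begin{Proposition}\label{chartwo}
Every $\lambda\in H^0(X,\Omega^1_X)$ satisfies $d\lambda\cdot u(\lambda)=0$ in $H^2(X,\Omega^2_X)$.
\end{Proposition}

To divide the identity of Proposition \ref{mainidentity} by $2$, we work with local liftings to $W_3$. For $c\in k$, we write $4c\in W_3$ for $4$ times any lifting of $c$. The map $c\mapsto 4c$ is injective.

\subsection{A trace modulo \texorpdfstring{$8$}{8}}
Every finite set of closed points of $X$ has an affine open neighborhood that is \'etale over $\mathbb{A}^2$. Choose a non-empty open set $U_0$ of this kind, then a second one $U_1$ that meets every irreducible component of $X\setminus U_0$, and finally a non-empty third one $U_2$ that contains the finite set $X\setminus(U_0\cup U_1)$. Let $x_i,y_i$ be \'etale coordinates on $U_i$.

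Choose $\widetilde U_i$ and $g_{ij}$ over $W_3$ as in Section \ref{obstruction}, and lift the coordinates to $\widetilde U_i$. Let $R^\bullet$ be the de Rham algebra of the affine $W_3$-scheme $\widetilde U_0|_{U_{012}}$. It carries the automorphism
$$
h=g_{01}\,g_{12}\,g_{02}^{-1},
$$
which is congruent to $1+2L_\xi$ modulo $4$, where $\xi=\xi_{012}$. It also contains the three subalgebras
\begin{align*}
R_1^\bullet&=\Omega^\bullet(\widetilde U_0|_{U_{01}}),&
R_2^\bullet&=g_{01}\,\Omega^\bullet(\widetilde U_1|_{U_{12}}),&
R_3^\bullet&=g_{01}g_{12}\,\Omega^\bullet(\widetilde U_2|_{U_{02}}).
\end{align*}
These are the de Rham algebras of liftings of $U_{01}$, $U_{12}$, and $U_{02}$, and their inclusions into $R^\bullet$ lift the restriction maps. Given forms $\alpha_i$ on $\widetilde U_i$ for $i=0,1,2$, we set
\begin{equation}\label{transport}
\alpha^{(0)}=\alpha_0,\qquad\alpha^{(1)}=g_{01}\alpha_1,\qquad\alpha^{(2)}=g_{01}g_{12}\alpha_2,\qquad\alpha^{(3)}=h\alpha_0.
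\end{equation}
Then, both $\alpha^{(j-1)}$ and $\alpha^{(j)}$ lie in $R_j^\bullet$, for $j=1,2,3$.

Let $t:\Omega^2_X(U_{012})\to H^2(X,\Omega^2_X)\to k$ be the composition of the map to \v Cech cohomology with $\Tr$. It kills every form that is regular on one of the $U_{ij}$, and $t(\beta)=t(C\beta)^2$ by \eqref{cartiertrace}. We apply $t$ to elements of $R^2$ after reducing them modulo $2$.

\begin{Lemma}\label{trace}
There is a $W_3$-linear map $T:R^2\to W_3$ lifting $t$ such that
\begin{enumerate}[(i)]
\item $T(dR^1)=0$ and $T\circ h=T$, and
\item $T(R^2_j)=0$ for $j=1,2,3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The crystalline cohomology of a smooth affine $k$-scheme over $W_3$ is the de Rham cohomology of any smooth lifting, compatibly with morphisms of liftings \cite[Corollary 7.4]{BO}. In particular, $R^2/dR^1=H^2_{\cris}(U_{012}/W_3)$, and $h$ acts trivially on this module because it lifts the identity.

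The Mayer--Vietoris spectral sequence of the cover $\{U_0,U_1,U_2\}$ for crystalline cohomology has $E_1^{ab}=0$ unless $0\leq a,b\leq 2$. Therefore,
$$
H^4_{\cris}(X/W_3)=E_2^{2,2}=R^2/(dR^1+R_1^2+R_2^2+R_3^2).
$$
This module is free of rank $1$ over $W_3$ by \cite[Chapter VII]{Berthelot}. The map $t$ induces a non-zero linear form on its reduction modulo $2$, and we let $T$ be any lifting of this form.
\end{proof}

\subsection{Proof of Proposition \ref{chartwo}}
We have to show that $t\big((\iota_\xi\lambda)\,d\lambda\big)=0$. On $U_i$, define a quadratic map $q_i:\Omega^1\to\Omega^2$ by
$$
q_i(a\,dx_i+b\,dy_i)=ab\;dx_i\wedge dy_i.
$$
It satisfies $q_i(\mu+\nu)=q_i(\mu)+q_i(\nu)+\mu\wedge\nu$. Let $\dv\xi$ be the divergence of $\xi$ with respect to $dx_0\wedge dy_0$.

Choose liftings $\lambda_i$ of $\lambda$ to $\widetilde U_i$ and define $\lambda^{(0)},\dots,\lambda^{(3)}$ by \eqref{transport}. We compute $T(\lambda^{(0)}\wedge\lambda^{(3)})$ in two ways. Expanding $h$ in the coordinates $x_0,y_0$ (see Lemma \ref{expansion}), we find
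\begin{equation}\label{firstway}
T(\lambda^{(0)}\wedge\lambda^{(3)})=4\Big(t\big((\iota_\xi\lambda)\,d\lambda\big)+t\big(q_0(L_\xi\lambda)\big)+t(\lambda\wedge d\dv\xi)^2\Big).
\end{equation}
So, it suffices to prove that
\begin{equation}\label{secondway}
T(\lambda^{(0)}\wedge\lambda^{(3)})=4\Big(t\big(q_0(L_\xi\lambda)\big)+t(\lambda\wedge d\dv\xi)^2\Big).
\end{equation}

\smallskip
\underline{Step 1:} Write $\lambda^{(j)}-\lambda^{(j-1)}=2\mu_j$ with $\mu_j\in R^1_j$. Since $\lambda^{(3)}=h\lambda^{(0)}$, we have $\mu_1+\mu_2+\mu_3\equiv L_\xi\lambda$ modulo $2$. Expanding gives
$$
\sum_{j=1}^3\lambda^{(j-1)}\wedge\lambda^{(j)}=\lambda^{(0)}\wedge\lambda^{(3)}+4\sum_{i<j}\mu_i\wedge\mu_j.
$$
By Lemma \ref{trace} (ii), $T$ kills each term on the left. As $-4=4$ in $W_3$, we get
$$
T(\lambda^{(0)}\wedge\lambda^{(3)})=4\,t\Big(\sum_{i<j}\mu_i\wedge\mu_j\Big)=4\,t\Big(q_0(L_\xi\lambda)+\sum_{j=1}^3q_0(\mu_j)\Big).
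$$
The forms $q_0(\mu_1)$, $q_0(\mu_3)$, and $q_1(\mu_2)$ are regular on $U_{01}$, $U_{02}$, and $U_{12}$, respectively, so $t$ kills them. Hence,
\begin{equation}\label{stepone}
T(\lambda^{(0)}\wedge\lambda^{(3)})=4\Big(t\big(q_0(L_\xi\lambda)\big)+t\big(q_0(\mu_2)+q_1(\mu_2)\big)\Big).
\end{equation}

\smallskip
\underline{Step 2:} Apply \eqref{transport} to the volume forms $\omega_i=dx_i\wedge dy_i$ on $\widetilde U_i$. We have $\omega^{(j)}=J_j\,\omega^{(j-1)}$ for a unit $J_j$ of $R^0_j$. Set $\eta_j=dJ_j/J_j\in R^1_j$. By Lemma \ref{wu} (ii), we have $C\big(q_0(\mu_2)+q_1(\mu_2)\big)=\mu_2\wedge\eta_1$ modulo $2$, and therefore
\begin{equation}\label{steptwo}
t\big(q_0(\mu_2)+q_1(\mu_2)\big)=t(\mu_2\wedge\eta_1)^2.
\end{equation}

\smallskip
\underline{Step 3:} Since $J_1J_2J_3=h\omega_0/\omega_0\equiv 1+2\dv\xi$ modulo $4$, we have
$$
\eta_1+\eta_2+\eta_3\equiv 2\,d\dv\xi\pmod 4.
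$$
By Lemma \ref{trace} (ii), $T$ kills $\lambda^{(1)}\wedge\eta_1$, $\lambda^{(1)}\wedge\eta_2$, and $\lambda^{(2)}\wedge\eta_3$. The sum of these three forms is
$$
\lambda^{(1)}\wedge(\eta_1+\eta_2+\eta_3)+2\mu_2\wedge\eta_3\equiv 2\,(\lambda\wedge d\dv\xi+\mu_2\wedge\eta_3)\pmod 4.
$$
Thus, $t(\lambda\wedge d\dv\xi)=t(\mu_2\wedge\eta_3)$. Now, $\eta_3\equiv\eta_1+\eta_2$ modulo $2$, and $\mu_2\wedge\eta_2$ is regular on $U_{12}$. It follows that
\begin{equation}\label{stepthree}
t(\mu_2\wedge\eta_1)=t(\lambda\wedge d\dv\xi).
\end{equation}
Equations \eqref{stepone}, \eqref{steptwo}, and \eqref{stepthree} together give \eqref{secondway}. \qed

\section{Examples}\label{examples}

\begin{Example}[\emph{Hyperk\"ahler varieties}]\label{basic}
A K3 surface is hyperk\"ahler. Indeed, a torsion line bundle $L$ has $\chi(L)=2$, so $L$ or $L^{-1}$ has a section and $L$ is trivial. If a complex projective hyperk\"ahler manifold is spread out over a finitely generated ring, then (H1), (H2), and (H3) hold for all geometric fibers over a dense open subset of the base. After shrinking this subset, the absence of vector fields follows from semicontinuity. The point of Theorem (A) is that $h^0(T)$ cannot jump at any fiber, however special, at which these three conditions persist and $p\nmid 2n$.
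\end{Example}

\begin{Example}[\emph{A condition on the Picard scheme is necessary}]\label{enriques}
A supersingular Enriques surface $X$ in characteristic $2$ has $\omega_X\cong\OO_X$ and trivial \'etale fundamental group, so it satisfies (H1) and (H2). It has $\Pic^\tau_X\cong\alpha_2$ and $h^0(X,T_X)=1$. In fact, $\Aut^0_X\cong\mu_2$ if $X$ is generic \cite[Corollary 1.2]{Martin}. Thus, (H3) cannot be replaced by the triviality of the \'etale fundamental group in Theorem (A). We refer to \cite{Srivastava} for related pathologies of the Hilbert schemes of $X$.
\end{Example}

\begin{Example}[\emph{Surfaces with $p_g=2$}]\label{genustwo}
By \cite[Theorem (D) and Section 5.3]{Martin}, there are Jacobian elliptic surfaces $X\to\mathbb{P}^1$ with a non-zero global vector field and singular fibers of type $(\mathrm{II},\mathrm{I}^*_{27})$ if $p=3$, and of type $(\mathrm{III},\mathrm{I}_{32})$ if $p=2$. In both cases, $c_2(X)=36$. Hence, $K_X$ is the class of a fiber $F$, $H^1(X,\OO_X)=0$, and $p_g=2$.

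The group $\Pic(X)$ is torsion-free. Otherwise, Riemann--Roch would give an effective divisor that is numerically but not linearly equivalent to $F$, which is impossible because the fibration has a section. Contracting a $2$-form with the vector field gives a non-zero global $1$-form. By Lemma \ref{torsors}, $X$ must then carry a global $1$-form that is not closed. So, Theorem (B) (ii) and (iii) do not extend to $p_g=2$.
\end{Example}

\section{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem (C)]
If $p\nmid 2n$, this is Proposition \ref{mainidentity}. The remaining case $n=1$, $p=2$ is Proposition \ref{chartwo}.
\end{proof}

We deduce Theorem (A) from the following more precise statement.

\begin{Theorem}\label{refined}
Let $X$ be a variety such that $H^0(X,\Omega^2_X)=k\sigma$ and $H^2(X,\OO_X)=k\theta$. Assume that
\begin{enumerate}[(1)]
\item $\dim X=2n$ is prime to $p$ and $\sigma^{[n]}\cdot\theta^n\neq0$, or
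\item there is a morphism $f:S\to X$ from a surface with $f^*(\sigma\cdot\theta)\neq 0$.
\end{enumerate}
Then, all global $1$-forms on $X$ are closed. Hence, $H^0(X,\Omega^1_X)=0$ if and only if $X$ has no non-trivial $\alpha_p$- or $\mu_p$-torsors.
\end{Theorem}

\begin{proof}
Seeking a contradiction, assume that $d$ is non-zero on $H^0(X,\Omega^1_X)$. By Corollary \ref{ranks} (i), so is $u$. A vector space is not the union of two proper subspaces, so there is a global $1$-form $\lambda$ with
$$
d\lambda=a\sigma\quad\text{and}\quad u(\lambda)=b\theta,\qquad a,b\in k^\times.
$$
In Case (1), Theorem (C) gives $a^nb^n\sigma^{[n]}\cdot\theta^n=0$. In Case (2), Corollary \ref{ranks} (ii) and Theorem (C) for $S$ give
$$
ab\,f^*(\sigma\cdot\theta)=d(f^*\lambda)\cdot u(f^*\lambda)=0.
$$
Both contradict our assumption. The last statement is Lemma \ref{torsors}.
\end{proof}

\begin{proof}[Proof of Theorem (A)]
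In Case (a), Condition (1) of Theorem \ref{refined} holds, since $\sigma^{[n]}$ trivializes $\Omega^{2n}_X$ and $\theta^n\neq0$. In Case (b), Condition (2) holds with $S=X$. In Case (c), Condition (2) holds by Lemma \ref{findsurface}, and the assumption $\theta^n\neq 0$ is not needed. So, $H^0(X,\Omega^1_X)=0$ by (H3). Finally, $\sigma$ induces an isomorphism $T_X\cong\Omega^1_X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{modulicorollary}]
The group scheme $\Aut_X$ is locally of finite type with trivial Lie algebra, hence \'etale. The functor $\Def_X$ is prorepresentable by \cite{Schlessinger}, since $H^0(X,T_X)=0$. As $H^0(X,\Omega^1_X)$ and $H^1(X,\OO_X)$ vanish, so does $H^1_{\dR}(X)$. The last claim follows from the universal coefficient sequence
\begin{equation}\label{uct}
0\to H^i_{\cris}(X/W(k))/p\to H^i_{\dR}(X)\to H^{i+1}_{\cris}(X/W(k))[p]\to0
\end{equation}
with $i=1$.
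\end{proof}

\begin{proof}[Proof of Theorem (B)]
For Claim (i), assume that $d$ is surjective. Since $h^2(X,\OO_X)=p_g$, Corollary \ref{ranks} (i) shows that $u$ is surjective as well. The pairing $\Tr(d\lambda\cdot u(\lambda'))$ is then the pullback of the perfect pairing $H^0(X,\Omega^2_X)\times H^2(X,\OO_X)\to k$ along two surjections, so it has rank $p_g$. It is alternating by Theorem (C), hence $p_g$ is even.

Claim (ii) is trivial if $p_g=0$ and follows from Claim (i) if $p_g=1$.

As for Claim (iii), we have $H^0(X,\Omega^1_X)=0$ by Claim (ii) and Lemma \ref{torsors}. Contraction with a non-zero $2$-form embeds $T_X$ into $\Omega^1_X$, so $H^0(X,T_X)=0$. By Serre duality, $H^j(X,\Omega^i_X)=0$ whenever $i+j$ is odd. Hence, the Hodge--de Rham spectral sequence degenerates and the de Rham cohomology vanishes in odd degrees. By \eqref{uct}, the crystalline cohomology vanishes in odd degrees and is torsion-free in even degrees.
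\end{proof}

\begin{proof}[Proof of Theorem (D)]
Replacing $L$ by a power that is prime to $p$, we may assume that $L$ is very ample. Let $S\subseteq X$ be the intersection of $2n-2$ general members of $|L|$. By \eqref{projection}, the pairing $(a,b)\mapsto\Tr_S(ab|_S)$ on $H^2_{\dR}(X)$ is non-degenerate.

Let $\Fil_j\subseteq H^*_{\dR}$ be the image of the cohomology of $\tau_{\leq j}\Omega^\bullet$, so that $\Fil_\bullet$ is the filtration of the conjugate spectral sequence. It is functorial and satisfies $\Fil_0\cdot\Fil_1\subseteq\Fil_1$. On the surface $S$, we have $\Fil_1H^4_{\dR}(S)=0$, because $H^4(S,\OO_S)=H^3(S,\Omega^1_S)=0$. Therefore, $\Fil_0H^2_{\dR}(X)$ is orthogonal to $\Fil_1H^2_{\dR}(X)$.

The space $\Fil_0H^2_{\dR}(X)$ is the cokernel of $d_2:H^0(X,\Omega^1_X)\to H^2(X,\OO_X)$, so it is non-zero by Theorem (A). Since the pairing is non-degenerate, it follows that $\Fil_1H^2_{\dR}(X)\neq H^2_{\dR}(X)$. In other words, the subspace $E_\infty^{0,2}\subseteq H^0(X,\Omega^2_X)=k\sigma$ is non-zero, and so $d_2(\sigma)=0$. By Theorem \ref{differential}, this means $\iota_{\ob}\sigma=0$. As $\sigma$ induces an isomorphism $H^2(X,T_X)\cong H^2(X,\Omega^1_X)$, we conclude that $\ob(X)=0$. The statements for $p>2n$ follow from \cite[Corollaires 2.4 and 2.8]{DI}.
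\end{proof}

\section{Appendix: Some local identities}\label{appendix}

In this section, $p=2$, and we prove the two formulas used in Section \ref{two}. Consider a smooth affine surface over $k$ with \'etale coordinates $x,y$. We set $\omega=dx\wedge dy$ and $q(a\,dx+b\,dy)=ab\,\omega$, and we denote partial derivatives by subscripts. For every function $f$, we have $f_{xx}=f_{yy}=0$. Writing $f=f_0^2+f_1^2x+f_2^2y+f_3^2xy$, we also have $f_{xy}=f_3^2$ and $C(f\omega)=f_3\,\omega$.

\begin{Lemma}\label{wu}
The following hold:
\begin{enumerate}[(i)]
\item $C(q(df))=f_{xy}\,\omega$ for every function $f$.
\item Let $v,w$ be a second pair of \'etale coordinates with associated quadratic map $q'$, and write $dv\wedge dw=J\omega$. Then, every $1$-form $\mu$ satisfies
$$
C\big(q(\mu)+q'(\mu)\big)=\mu\wedge\frac{dJ}{J}.
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Claim (i) follows from $(f_xf_y)_{xy}=f_{xy}^2$.

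In Claim (ii), the maps $q$ and $q'$ have the same polarization, so $q+q'$ is additive. Since $C(f^2\beta)=fC(\beta)$, both sides of the claimed equation are linear in $\mu$. By symmetry in $v$ and $w$, it suffices to treat $\mu=dv$. Then, $q'(\mu)=0$ and the left hand side is $v_{xy}\,\omega$ by Claim (i). From $J=v_xw_y+v_yw_x$, we get
$$
J_x=v_xw_{xy}+v_{xy}w_x,\qquad J_y=v_{xy}w_y+v_yw_{xy}.
$$
Hence, $dv\wedge dJ=(v_xJ_y+v_yJ_x)\,\omega=v_{xy}J\omega$, as claimed.
\end{proof}

For the second formula, we return to the notation of Section \ref{two}, with $(x,y)=(x_0,y_0)$ and $q=q_0$.

\begin{Lemma}\label{expansion}
Every $\lambda\in R^1$ satisfies
$$
T(\lambda\wedge h\lambda)=4\Big(t\big((\iota_\xi\lambda)\,d\lambda\big)+t\big(q(L_\xi\lambda)\big)+t(\lambda\wedge d\dv\xi)^2\Big).
$$
\end{Lemma}

\begin{proof}
Write $h(x)=x+2r$ and $h(y)=y+2s$ with $r,s\in R^0$. The vector field $r\partial_x+s\partial_y$ lifts $\xi$, and we denote it by the same letter. Since $R^0$ is \'etale over $W_3[x,y]$, Taylor's formula gives
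$$
h(f)=f+2\,\xi(f)+4\,E(f),\qquad E=r^2\partial_x^{[2]}+rs\,\partial_x\partial_y+s^2\partial_y^{[2]},
$$
where $\partial_x^{[2]}$ and $\partial_y^{[2]}$ are the second Hasse derivatives. Note that $E(fg)=fE(g)+gE(f)+\xi(f)\xi(g)$.

For $\lambda=a\,dx+b\,dy$, we obtain $h\lambda=\lambda+2L_\xi\lambda+4\rho$ with
\begin{align*}
L_\xi\lambda&=\xi(a)\,dx+\xi(b)\,dy+a\,dr+b\,ds,\\
\rho&=E(a)\,dx+E(b)\,dy+\xi(a)\,dr+\xi(b)\,ds.
\end{align*}
Contracting $\lambda\wedge d\lambda=0$ with $\xi$ gives $\lambda\wedge\iota_\xi d\lambda=(\iota_\xi\lambda)\,d\lambda$, and therefore
$$
\lambda\wedge L_\xi\lambda=2(\iota_\xi\lambda)\,d\lambda-d\big((\iota_\xi\lambda)\lambda\big).
$$
Since $T$ kills exact forms, it follows that
$$
T(\lambda\wedge h\lambda)=4\Big(t\big((\iota_\xi\lambda)\,d\lambda\big)+t(\lambda\wedge\rho)\Big).
$$
So, it remains to show that
\begin{equation}\label{remains}
t\big(\lambda\wedge\rho+q(L_\xi\lambda)\big)=t(\lambda\wedge d\dv\xi)^2.
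\end{equation}

Modulo $2$, we have
\begin{align*}
\lambda\wedge\rho&=\Big(a\big(E(b)+\xi(a)r_y+\xi(b)s_y\big)+b\big(E(a)+\xi(a)r_x+\xi(b)s_x\big)\Big)\,\omega,\\
q(L_\xi\lambda)&=\big(\xi(a)+ar_x+bs_x\big)\big(\xi(b)+ar_y+bs_y\big)\,\omega.
\end{align*}
Adding these and setting $c=ab$, we find $\lambda\wedge\rho+q(L_\xi\lambda)=\Phi+\Psi$ modulo $2$, where
\begin{align*}
\Phi&=\big(E(c)+\xi(c)(r_x+s_y)+c\,(r_xs_y-r_ys_x)\big)\,\omega,\\
\Psi&=a^2q(dr)+b^2q(ds).
\end{align*}
The form $\Phi$ appears in the expansion
$$
h(c\,\omega)=c\,\omega+2\,d\big(\iota_\xi(c\,\omega)\big)+4\Phi
$$
in $R^2$, so $t(\Phi)=0$ by Lemma \ref{trace} (i). Finally, Lemma \ref{wu} (i) and $\dv\xi=r_x+s_y$ show that
$$
C(\Psi)=(a\,r_{xy}+b\,s_{xy})\,\omega=\lambda\wedge d\dv\xi.
$$
Hence, $t(\Psi)=t(\lambda\wedge d\dv\xi)^2$, which proves \eqref{remains}.
\end{proof}

\end{document}
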